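# Electrical network rules for reinforced random walks on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the vertex reinforced jump process and the linearly edge reinforced random walk on an arbitrary locally finite graph. We prove that their critical parameters always satisfy $W_c\le a_c\le W_c+1$, and that the constant $1$ is optimal. We also prove that, among graphs of bounded degree, the existence of a transient phase is invariant under rough isometries. Both results come from an exact formula: the order parameter of the jump process is a constant minus a Stieltjes function of each edge weight, as is minus an effective resistance. This gives a series law and a rule for averaging random weights, which extend to graphs with cycles a kind of computation previously confined to trees.

## 1. Introduction

Let $G$ be an infinite, connected, locally finite graph whose edges carry positive weights $W_e$. The *vertex reinforced jump process* (VRJP) is a continuous-time walk $X$ which, when at $x$ at time $t$, jumps to a neighbor $y$ at rate $W_{xy}L(t,y)$, where
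$$L(t,y)=1+\int_0^t\mathbf 1_{\{X(s)=y\}}\,ds .$$
For constant weights $W=c^2$ this is, up to a linear change of time, the VRJP$(c)$ of Davis and Volkov [6]. The *linearly edge reinforced random walk* (LERRW) of Coppersmith and Diaconis [5], with initial weights $a_e>0$, is a discrete-time walk. It crosses an adjacent edge $e$ with probability proportional to $a_e$ plus the number of its previous crossings of $e$. We call either process *transient* if, with positive probability, it visits every vertex only finitely often.

Both models were first solved on trees. Pemantle [16] located the phase transition of the LERRW, and Basdevant and Singh [3] located that of the VRJP on Galton–Watson trees. The latter asked why the VRJP should share the phase transition of a walk in random environment, as the LERRW does. They also pointed out that even monotonicity in the parameter was unknown on graphs with cycles. Sabot and Tarrès [19] then identified the environment of the VRJP with the supersymmetric sigma model $H^{2|2}$, and showed that the LERRW is a VRJP with random weights. Poudevigne [17] proved monotonicity on every graph. Hence, for constant weights, there are thresholds $W_c(G),a_c(G)\in[0,\infty]$ below which the processes are recurrent and above which they are transient. Both thresholds are positive when degrees are bounded [1, 19].

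On graphs with cycles, the main results have been proved separately for each model. Transience on $\mathbb Z^d$, $d\ge3$, was obtained for the VRJP in [10, 19] and required a further argument for the LERRW [9]. Recurrence on $\mathbb Z^2$ was obtained for the LERRW in [15, 21] and later for the VRJP in [12, 18]. The proofs of transience also depend on the local geometry of the lattice.

For simple random walk such difficulties do not arise, because of the rules of electrical networks. In particular, transience is invariant under rough isometries ([11], and [14, Chapter 2]). Poudevigne's theorem is the counterpart of one of these rules, Rayleigh's monotonicity. It does not allow one to replace an edge by a path, or a random weight by an average. This paper supplies these two rules. Our first result compares the two models on every graph.

**Theorem 1.1.** *For every infinite, connected, locally finite graph $G$,*
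$$W_c(G)\le a_c(G)\le W_c(G)+1 .$$
*More generally, if the LERRW with weights $(a_e)$ is transient, then so is the VRJP with weights $(a_e)$. If the VRJP with weights $(W_e)$ is transient, then so is the LERRW with weights $(W_e+1)$. The constant $1$ cannot be lowered, even among trees of maximal degree $3$.*

In particular, one process has a transient phase if and only if the other does. The transience theorem of [9] thus follows from that of [10, 19], and the recurrence of the planar VRJP from that of the planar LERRW.

Our second result compares different graphs. An *$(\ell,m)$-embedding* of $G'$ in $G$ consists of:

- a map $\varphi$ from the vertices of $G'$ to those of $G$, with finite fibers;
- for each edge $\{x,y\}$ of $G'$, a path in $G$ from $\varphi(x)$ to $\varphi(y)$ of length at most $\ell$, such that each edge of $G$ lies on at most $m$ of these paths.

**Theorem 1.2.** *If $G'$ has an $(\ell,m)$-embedding in $G$, then*
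$$W_c(G)\le \ell m\,\big(W_c(G')+1\big).$$
*Consequently, if two graphs of bounded degree are roughly isometric, then either both processes have a transient phase on both graphs, or both processes are recurrent on both graphs for all constant weights.*

Here is the formula behind these theorems. Run the VRJP on a finite connected weighted graph from a vertex $\delta$. The ratio $L(t,x)/L(t,\delta)$ converges a.s. to a limit $\psi(x)$, and $\log\psi$ is the $H^{2|2}$ field pinned at $\delta$ [19]. On a single edge, $\psi$ is the variable $m_c(\infty)$ of [3]. Fix a vertex $o$ and $\kappa>0$, and put
$$\Theta=\mathbf E\Big[\frac{\psi(o)}{\kappa+\psi(o)}\Big].\tag{1}$$

**Theorem 1.3.** *Let $i,j$ be distinct vertices. Write $\Theta(x)$ for the value of (1) when $W_{ij}=x$, the other weights being fixed, and $\Theta(\infty)$ for its value when $i$ and $j$ are identified. There is a finite positive measure $\rho$ on $[0,\infty)$ such that*
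$$\Theta(x)=\Theta(\infty)-\int_{[0,\infty)}\frac{\rho(dt)}{x+t}\tag{2}$$
*for every $x\ge0$ for which the graph is connected.*

As a function of one conductance $x$, an effective resistance has the form $R(\infty)+r/(x+t)$. So $-\Theta$ is a mixture of functions of exactly this kind. It is concave in the resistance $1/x$ as well as convex in the conductance $x$, and the first of these properties drives our results.

The reduction to two vertices and the change of variables used to prove (2) are those of Poudevigne [17], who used them to build a martingale coupling. The new point is the closed form (2) and its use for comparisons which are not monotone.

**Corollary 1.4.** *Let the weights $W_e$ be independent, with $\mathbf E[W_e]$ and $\mathbf E[1/W_e]$ finite. If the VRJP with weights $1/\mathbf E[1/W_e]$ is transient, then so is the VRJP with the random weights. If the latter is transient, then so is the VRJP with weights $\mathbf E[W_e]$.*

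These are the classical harmonic and arithmetic bounds of homogenization theory. They explain the constant in Theorem 1.1: a Gamma variable of shape $a$ has mean $a$ and harmonic mean $a-1$. Theorem 1.2 also gives a phase transition on graphs with no symmetry at all.

**Corollary 1.5.** *We have $0<W_c\le a_c<\infty$ on the following graphs:*

1. *every graph of bounded degree roughly isometric to $\mathbb Z^d$, $d\ge3$;*
2. *almost surely, the infinite cluster of bond percolation on $\mathbb Z^d$, for $d\ge4$ and every $p>p_c$.*

Let us state the limits of the method. It compares phases, and it says nothing about critical exponents on $\mathbb Z^d$, which we regard as the main open question for these processes. The harmonic bound is void when $\mathbf E[1/W_e]=\infty$. For this reason we do not prove that a transient phase survives the deletion of a small density of edges on a general graph, and Corollary 1.5(2) leaves out $d=3$.

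## 2. Preliminary results

We recall here the results of [13, 19, 20, 21] that we need, in the normalization of [4].

### 2.1. The VRJP on a finite network

A *network* is a finite connected weighted graph on $V\cup\{\delta\}$. Parallel edges are merged by adding their weights, and loops are discarded. We write $W$ for the matrix of weights on $V\times V$, and $\eta_x=W_{x\delta}$. For $\beta\in\mathbb R^V$ let $H=\operatorname{diag}(\beta)-W$. Then
$$\nu^{W,\eta}(d\beta)=\frac{\mathbf 1_{\{H>0\}}}{(2\pi)^{|V|/2}\sqrt{\det H}}\exp\Big(-\tfrac12\langle1,H1\rangle-\tfrac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle\Big)\,d\beta\tag{3}$$
is a probability measure, where $H>0$ means that $H$ is positive definite. Diagonal entries may be added to $W$; they translate $\beta$ and do not change the law of $H$.

The entries of $H^{-1}$ are nonnegative. The field of the introduction is distributed as
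$$\psi=H^{-1}\eta\ \text{ on }V,\qquad \psi(\delta)=1,$$
and it is positive [20, 21]. We take this as the definition of $\psi$.

**Proposition 2.1** (Restriction and conditioning; [21, Lemma 5], [13]). *Split $V$ into two sets $U$ and $S$. Then $\beta_U$ has law $\nu^{W_{UU},\,\eta_U+W_{US}1}$. Given $\beta_U$, the vector $\beta_S$ has law $\nu^{\check W,\check\eta}$, where*
$$\check W=W_{SS}+W_{SU}(H_{UU})^{-1}W_{US},\qquad\check\eta=\eta_S+W_{SU}(H_{UU})^{-1}\eta_U .$$

Solving $H\psi=\eta$ by blocks gives
$$\psi_S=(\operatorname{diag}(\beta_S)-\check W)^{-1}\check\eta,\qquad \psi_U=(H_{UU})^{-1}(\eta_U+W_{US}\psi_S).\tag{4}$$
So, given $\beta_U$, the vector $\psi_S$ is the field of the *reduced network* $(\check W,\check\eta)$ on $S\cup\{\delta\}$. Two vertices are adjacent in this network exactly when they are joined by a path with interior in $U$. In particular it is connected.

For $K>0$, put
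$$g_K(u)=\sqrt{\frac K{2\pi}}\;e^{-K(\cosh u-1)} .$$
Throughout, $\xi$ is an independent standard Gaussian variable. Since $\cosh u-1=2\sinh^2(u/2)$, a change of variable gives
$$\int_{\mathbb R} h\big(2\sinh(u/2)\big)\cosh(u/2)\,g_K(u)\,du=\mathbf E\big[h(\xi/\sqrt K)\big].\tag{5}$$

If $V$ is a single vertex and $\eta=K$, we write $M_K$ for $\psi$. By (3), $\log M_K$ has density $g_K(u)e^{-u/2}$. Taking even parts and using (5) with $h(y)=1$ and $h(y)=1+y^2$, we get
$$\mathbf E[M_K]=1,\qquad \mathbf E[1/M_K]=1+1/K .\tag{6}$$

### 2.2. Infinite graphs

For a finite set $\Lambda$ of vertices of $G$, let $G_\Lambda$ be the network obtained by identifying all vertices outside $\Lambda$ to a single vertex $\delta$.

**Proposition 2.2** (Sabot and Zeng [21, Theorem 1]). *Let $(\Lambda_n)$ be an increasing exhaustion of $G$ by finite connected sets. The fields of the networks $G_{\Lambda_n}$ can be coupled so that they converge a.s. to a limit $\psi_\infty$, which is either identically zero or everywhere positive. The VRJP visits every vertex finitely often with probability $\mathbf P\{\psi_\infty>0\}$, and otherwise visits every vertex infinitely often.*

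Write $\Theta(N)$ for (1) computed in a network $N$. By bounded convergence, the limit
$$\Theta(G,W)=\lim_{n\to\infty}\Theta(G_{\Lambda_n})$$
exists, and
$$\text{the VRJP with weights $W$ is transient}\iff\Theta(G,W)>0 .\tag{7}$$
This equivalence holds for any choice of $o$ and $\kappa$.

**Proposition 2.3** (Sabot and Tarrès [19, Theorem 1]). *The LERRW with weights $(a_e)$ has the law of the jump chain of a VRJP whose weights $W_e$ are independent Gamma variables of shape $a_e$ and scale $1$.*

## 3. Proofs of the theorems

### 3.1. The network on $\{1,2,\delta\}$

The following lemma is a form of the change of variables in [17]. We include the computation.

**Lemma 3.1.** *Consider a network with $V=\{1,2\}$ and $W_{12}=w$. Put $\sigma=\eta_1+\eta_2$ and*
$$Q=\eta_1\psi(1)+\eta_2\psi(2),\qquad u=\log\frac{\psi(1)}{\psi(2)},\qquad B(u)=\frac{\eta_1e^{u/2}+\eta_2e^{-u/2}}\sigma .$$
*Then $Q/\sigma$ has the law of $M_\sigma$, whatever the value of $w$. Given $Q$, the variable $u$ has density $g_K(u)B(u)$, with $K=w+\eta_1\eta_2/Q$.*

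*Proof.* Write $\psi_k=\psi(k)$. The equation $H\psi=\eta$ determines the diagonal entries of $H$:
$$h_1=\frac{\eta_1+w\psi_2}{\psi_1},\qquad h_2=\frac{\eta_2+w\psi_1}{\psi_2}.$$
Therefore
$$\det H=h_1h_2-w^2=\frac{QK}{\psi_1\psi_2}.$$
Since the network is connected, $Q$ and $K$ are positive. Thus $(\psi_1,\psi_2)\mapsto(h_1,h_2)$ is a bijection from $(0,\infty)^2$ onto $\{H>0\}$. Its Jacobian in the variables $(\log\psi_1,\log\psi_2)$ equals $h_1h_2-w^2=\det H$.

Next, we have
$$Q\Big(\frac{\eta_1}{\psi_1}+\frac{\eta_2}{\psi_2}\Big)=\sigma^2+2\eta_1\eta_2(\cosh u-1).$$
So the exponent in (3) is
$$-\frac12\Big(\frac{\eta_1}{\psi_1}+\frac{\eta_2}{\psi_2}\Big)-w(\cosh u-1)-\frac Q2+\sigma=-\frac{(Q-\sigma)^2}{2Q}-K(\cosh u-1).$$

Finally,
$$\psi_1=\frac{Qe^{u/2}}{\sigma B(u)},\qquad\psi_2=\frac{Qe^{-u/2}}{\sigma B(u)} .\tag{8}$$
Hence $\sqrt{\det H}=\sigma B(u)\sqrt{K/Q}$, and the map $(u,\log Q)\mapsto(\log\psi_1,\log\psi_2)$ has Jacobian $1$. The density of $(Q,u)$ is therefore
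$$\frac{\sigma}{\sqrt{2\pi Q^3}}\,e^{-(Q-\sigma)^2/(2Q)}\times g_K(u)B(u).$$
The even part of $B$ is $\cosh(u/2)$, so the second factor has integral $1$ in $u$, by (5). The first factor is the density of $\sigma M_\sigma$. ∎

The next identity is the source of the Stieltjes form.

**Lemma 3.2.** *Let $\alpha>0$ and $s,s'\in[-1,1]$. Put*
$$A(u)=\alpha\big(\cosh\tfrac u2+s\sinh\tfrac u2\big),\qquad B(u)=\cosh\tfrac u2+s'\sinh\tfrac u2,\qquad r=\frac{\alpha s+\kappa s'}{\alpha+\kappa}.$$
*If $u$ has density $g_KB$, then*
$$\mathbf E\Big[\frac{A(u)/B(u)}{\kappa+A(u)/B(u)}\Big]=\frac\alpha{\kappa+\alpha}-\frac{\kappa\alpha^2(s-s')^2}{(\kappa+\alpha)^3}\;\mathbf E\Big[\frac{\xi^2}{4K+(1-r^2)\xi^2}\Big].$$

*Proof.* Put $v=\tanh(u/2)$. The left side is the integral against $g_K$ of
$$\frac{AB}{\kappa B+A}=\cosh\tfrac u2\cdot\frac{\alpha}{\kappa+\alpha}\cdot\frac{(1+sv)(1+s'v)}{1+rv}.$$
Division gives
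$$\frac{(1+sv)(1+s'v)}{1+rv}=1+(s+s'-r)v+(s-r)(s'-r)\frac{v^2}{1+rv},$$
and
$$(s-r)(s'-r)=-\frac{\kappa\alpha(s-s')^2}{(\kappa+\alpha)^2}.$$
Since $g_K$ is even, we may keep only the even part in $v$. This removes the linear term and replaces $v^2/(1+rv)$ by $v^2/(1-r^2v^2)$. With $y=2\sinh(u/2)$ we have $v^2=y^2/(4+y^2)$, so
$$\frac{v^2}{1-r^2v^2}=\frac{y^2}{4+(1-r^2)y^2}.$$
We conclude with (5). ∎

### 3.2. Proof of Theorem 1.3

*Case 1: $i,j\ne\delta$.* Apply Proposition 2.1 with $S=\{i,j\}$. The law of $\beta_U$ does not involve $x=W_{ij}$. The reduced network has weight $x+w_0$ between $i$ and $j$, and weights $\check\eta_i,\check\eta_j$ towards $\delta$. By (4),
$$\psi(o)=p_0+p_i\psi(i)+p_j\psi(j).$$
The coefficients $w_0,\check\eta_i,\check\eta_j,p_0,p_i,p_j$ are nonnegative functions of $\beta_U$ which do not involve $x$. The last formula also holds, trivially, when $o\notin U$.

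Apply Lemma 3.1 to the reduced network, with $\sigma=\check\eta_i+\check\eta_j$. The joint law of $(\beta_U,Q)$ does not depend on $x$. Given this pair, $u$ has density $g_KB$, with
$$K=x+t_0,\qquad t_0=w_0+\check\eta_i\check\eta_j/Q .$$
By (8), $\psi(o)=A(u)/B(u)$, where
$$A(u)=\frac{p_0\check\eta_i+p_iQ}{\sigma}\,e^{u/2}+\frac{p_0\check\eta_j+p_jQ}{\sigma}\,e^{-u/2}.$$
Both $A$ and $B$ are nonnegative combinations of $e^{u/2}$ and $e^{-u/2}$, and $B(0)=1$. They therefore have the form required by Lemma 3.2, with
$$\alpha=A(0)=p_0+(p_i+p_j)\,Q/\sigma>0 .$$
The variables $\alpha,s,s',r,t_0$ are functions of $(\beta_U,Q)$ which do not involve $x$.

Taking expectations in Lemma 3.2, we obtain
$$\Theta(x)=\mathbf E\Big[\frac\alpha{\kappa+\alpha}\Big]-\mathbf E\Big[\frac Z{x+T}\Big],\tag{9}$$
where
$$Z=\frac{\kappa\alpha^2(s-s')^2\,\xi^2}{4(\kappa+\alpha)^3},\qquad T=t_0+\frac{(1-r^2)\,\xi^2}4 .$$
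The law of $(\alpha,Z,T)$ does not depend on $x$. We have $0\le Z\le\xi^2$, and $T\ge0$ because $|r|\le1$. So $\rho(dt)=\mathbf E[Z;\,T\in dt]$ is a finite positive measure on $[0,\infty)$.

It remains to recognize the first term of (9). In the network where $i$ and $j$ are identified, $\beta_U$ has the same law as before, and the reduced network is a single vertex joined to $\delta$ with weight $\sigma$. Given $\beta_U$, formula (4) shows that $\psi(o)$ is distributed there as $p_0+(p_i+p_j)M_\sigma$. By Lemma 3.1, this is the conditional law of $\alpha$. The first term of (9) is therefore $\Theta(\infty)$.

*Case 2: $j=\delta$.* Take $S=\{i\}$. Again the law of $\beta_U$ does not involve $x$. The reduced network is one edge of weight $K=x+t_0$, and $\psi(o)=p_0+p_i\psi(i)$. The coefficients $t_0,p_0,p_i$ are nonnegative functions of $\beta_U$ which do not involve $x$.

Given $\beta_U$, the variable $u=\log\psi(i)$ has density $g_KB$ with $B(u)=e^{-u/2}$. Moreover $\psi(o)=A(u)/B(u)$ with $A(u)=p_ie^{u/2}+p_0e^{-u/2}$. Lemma 3.2 gives (9), now with $\alpha=p_0+p_i$. By Proposition 2.1 and (4), this $\alpha$ has the law of $\psi(o)$ in the network where $i$ is identified with $\delta$. ∎

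### 3.3. The network rules

Part (a) below is Poudevigne's monotonicity for the function $\Theta$, which we recover from (2). The reduction of a path to an edge of random weight, used in part (c), also appears in [8].

**Proposition 3.3.** *The following hold in every network.*

**(a)** *$\Theta$ does not decrease when a weight is increased, when an edge is added, or when two vertices are identified. It does not change when a new vertex is attached by a single edge.*

**(b)** *Suppose that one edge, possibly parallel to others, has a random positive weight $Y$. Write $\Theta(y)$ for the value of $\Theta$ when this weight equals $y$. Then*
$$\Theta\big(1/\mathbf E[1/Y]\big)\le\mathbf E[\Theta(Y)]\le\Theta(\mathbf E[Y]),$$
*each inequality being valid when the corresponding mean is finite.*

**(c)** *$\Theta$ does not decrease when an edge of weight $x$ is replaced by a path with new interior vertices and weights $w_1,\dots,w_n$, provided that*
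$$\prod_{k=1}^n\Big(1+\frac1{w_k}\Big)\le1+\frac1x .$$

*Proof.* (a) The first statement is immediate from (2). For the second, let $z$ be the new vertex and $y$ its neighbor. Apply (9) to the pair $\{y,z\}$. Since $z\ne o$ and $z$ has no other neighbor, we have $p_z=0$. If $y\neq\delta$, we also have $\check\eta_z=0$. In either case $A$ and $B$ are proportional, so $s=s'$ and $Z=0$. Thus $\Theta$ equals its value after $z$ is identified with $y$, which gives back the original network.

(b) Edges parallel to the given one only translate $\rho$, so $y\mapsto\Theta(y)$ has the form (2). For $t\ge0$, the function $y\mapsto1/(y+t)$ is convex and the function $z\mapsto z/(1+tz)$ is concave. Jensen's inequality, applied to $Y$ and to $1/Y$, gives
$$\frac1{\mathbf E[Y]+t}\le\mathbf E\Big[\frac1{Y+t}\Big]\le\frac1{1/\mathbf E[1/Y]+t}.$$
It remains to integrate against $\rho$.

(c) Let $z\notin\{o,\delta\}$ be a vertex with exactly two neighbors, joined to it with weights $w_1$ and $w_2$. Apply Proposition 2.1 with $U=\{z\}$. Then $1/\beta_z$ has the law of $M_{w_1+w_2}/(w_1+w_2)$. Given $\beta_z$, the reduced network is obtained by removing $z$ and joining its two neighbors by an edge of weight $Y=w_1w_2/\beta_z$. This is also the case when one of the neighbors is $\delta$. By (6),
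$$\mathbf E[1/Y]=\frac{w_1+w_2+1}{w_1w_2}=\Big(1+\frac1{w_1}\Big)\Big(1+\frac1{w_2}\Big)-1 .$$
By (b), $\Theta$ is at least its value when the two edges are replaced by one edge of weight $1/\mathbf E[1/Y]$. Repeat this for each interior vertex of the path, then use (a). ∎

**Remark 3.4.** For $0<q<1$,
$$y^q=\frac{\sin\pi q}\pi\int_0^\infty\frac y{\kappa+y}\,\kappa^{q-1}\,d\kappa .$$
Since $\kappa$ was arbitrary, Proposition 3.3 also holds with $\mathbf E[\psi(o)^q]$ in place of $\Theta$. The comparisons below therefore apply in finite volume to the fractional moments that measure localization.

### 3.4. Proof of Corollary 1.4 and of the inequalities of Theorem 1.1

Let the weights of $G$ be independent. Put $\overline W_e=\mathbf E[W_e]$ and $\widehat W_e=1/\mathbf E[1/W_e]$. In $G_{\Lambda_n}$, apply Proposition 3.3(b) to each edge in turn, conditionally on the weights of the others. Letting $n\to\infty$ gives
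$$\Theta(G,\widehat W)\le\mathbf E[\Theta(G,W)]\le\Theta(G,\overline W).\tag{10}$$
The second inequality only requires the means $\overline W_e$ to be finite. By (7), the VRJP with the random weights is transient if and only if the middle term is positive. This proves Corollary 1.4.

Now let $W_e$ be Gamma of shape $a_e$. Then $\overline W_e=a_e$, and $\widehat W_e=a_e-1$ when $a_e>1$. By Proposition 2.3, the middle term of (10) is positive exactly when the LERRW with weights $(a_e)$ is transient. The two implications of Theorem 1.1 follow. For constant weights they give $W_c\le a_c\le W_c+1$. ∎

### 3.5. Optimality of the constant

Fix $\varepsilon\in(0,1)$ and let $W$ be large. Put
$$\mu=\mathbf E\big[(1+\xi^2/(4W))^{-1/2}\big],\qquad b=1/\mu\in(1,2).$$
Let $\mathbb T$ be a Galton–Watson tree with offspring in $\{1,2\}$ and mean $b$. By [3, Theorem 1.1 and its corollary], $W_c(\mathbb T)=W$ almost surely. A Taylor expansion gives $\mu=1-\frac1{8W}+\frac9{128W^2}+O(W^{-3})$, so
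$$\log b=\frac1{8W+4}+O(W^{-3}).\tag{11}$$

By [16], the LERRW on a tree, started at the root with constant weight $a$, is a random walk in an environment which is independent from vertex to vertex. At a vertex other than the root, the transition probabilities are Dirichlet, with parameter $(a+1)/2$ for the parent and $a/2$ for each child.

The walk is thus reversible for conductances $C_e$, which we may take to be at most $1$ on the edges at the root. Along a branch, the ratios of successive conductances are independent copies of a variable $R$. This variable is the quotient of independent Gamma variables of shapes $a/2$ and $(a+1)/2$. With $z=a/2+1/4$,
$$\mathbf E[R^{1/4}]=\frac{\Gamma(z)^2}{\Gamma(z-\frac14)\,\Gamma(z+\frac14)}.$$
Since $(\log\Gamma)''(z)=z^{-1}+\frac12z^{-2}+O(z^{-3})$ and $(\log\Gamma)^{(4)}(z)=O(z^{-3})$,
$$\log\mathbf E[R^{1/4}]=-\frac1{8a-4}+O(a^{-3}).\tag{12}$$

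Take $a=W+1-\varepsilon$. By (11) and (12),
$$\log\big(b\,\mathbf E[R^{1/4}]\big)=-\frac{\varepsilon}{8W^2}+O(W^{-3}),$$
which is negative for $W$ large. Then $\mathbf E\sum_eC_e^{1/4}<\infty$, so $\sum_eC_e<\infty$ almost surely and the walk is recurrent. Hence $a_c(\mathbb T)\ge W_c(\mathbb T)+1-\varepsilon$. This completes the proof of Theorem 1.1. ∎

### 3.6. Proof of Theorem 1.2

We first prove a comparison for arbitrary weights. It is the counterpart, for the VRJP, of routing a flow along prescribed paths.

**Proposition 3.5.** *Let $(G',W')$ and $(G,W)$ be infinite, connected, locally finite weighted graphs. Let $\varphi$ map the vertices of $G'$ to those of $G$, with finite fibers. For each edge $e'=\{x,y\}$ of $G'$, let $\gamma(e')$ be a self-avoiding path from $\varphi(x)$ to $\varphi(y)$, of length zero if these coincide. Suppose that there are positive numbers $w(e',e)$, for $e\in\gamma(e')$, such that*
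$$\sum_{e':\,e\in\gamma(e')}w(e',e)\le W_e\quad\text{for all }e,\qquad\prod_{e\in\gamma(e')}\Big(1+\frac1{w(e',e)}\Big)\le1+\frac1{W'_{e'}}\quad\text{for all }e'.$$
*Then $\Theta(G,W)\ge\Theta(G',W')$, where these are computed at vertices $o=\varphi(o')$ and $o'$ respectively.*

*Proof.* Let $\Lambda\ni o$ be a finite set of vertices of $G$. Let $\Lambda'$ be a finite set of vertices of $G'$ containing $\varphi^{-1}(\Lambda)$. We transform $G'_{\Lambda'}$ into $G_\Lambda$ in three steps, none of which decreases $\Theta$.

First, consider each edge $e'$ with an endpoint in $\Lambda'$ for which $\gamma(e')$ has positive length. Replace it by its own copy of $\gamma(e')$, with weights $w(e',e)$. By Proposition 3.3(c) and the second assumption, this does not decrease $\Theta$.

Second, give each vertex of the resulting network an image in $G_\Lambda$. A vertex $x\in\Lambda'$ is sent to $\varphi(x)$, and an interior vertex of a path is sent to the vertex that it copies. Images outside $\Lambda$ are read as $\delta$. The boundary vertex is also sent to $\delta$, which is consistent because $\Lambda'\supset\varphi^{-1}(\Lambda)$. Identify the vertices which have the same image. By Proposition 3.3(a), this does not decrease $\Theta$.

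The edges with a path of length zero have now become loops. We have obtained a connected network on a subset of the vertices of $G_\Lambda$ which contains $o$ and $\delta$. By the first assumption, its weights are at most those of $G_\Lambda$.

Third, attach the missing vertices one at a time, each by a single edge of $G_\Lambda$. This is possible because $G_\Lambda$ is connected. Then raise all weights to their values in $G_\Lambda$. By Proposition 3.3(a) again, $\Theta$ does not decrease.

Thus $\Theta(G_\Lambda)\ge\Theta(G'_{\Lambda'})$. Let $\Lambda'$ and then $\Lambda$ run through exhaustions. ∎

*Proof of Theorem 1.2.* We may assume that $W_c(G')<\infty$ and, after erasing loops, that the paths of the embedding are self-avoiding. Take $W'>W_c(G')$, and set $W=\ell m(W'+1)$ and $w(e',e)=W/m$. The first assumption of Proposition 3.5 holds because each edge lies on at most $m$ paths. The second holds because
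$$\Big(1+\frac mW\Big)^{\ell}\le\exp\Big(\frac1{W'+1}\Big)\le1+\frac1{W'} .$$
By (7), the VRJP on $G$ with weight $W$ is transient. Letting $W'\downarrow W_c(G')$ gives the inequality.

Now let $\varphi$ be a rough isometry from $G'$ to $G$, both of bounded degree. Its image is within bounded distance of every vertex, and for some constant $C\geq1$,
$$C^{-1}d(x,y)-C\le d(\varphi(x),\varphi(y))\le C\,d(x,y)+C .$$
Join the images of adjacent vertices by geodesics, which have length at most $2C$. By the lower bound, the preimage of any ball of radius $2C$ has bounded diameter, hence bounded size. So the fibers of $\varphi$ are finite, and each edge of $G$ lies on a bounded number of the geodesics.

This is an $(\ell,m)$-embedding for some $\ell$ and $m$. A rough inverse of $\varphi$ gives an embedding in the other direction. Thus $W_c(G)$ and $W_c(G')$ are both finite or both infinite, and Theorem 1.1 extends the conclusion to $a_c$. ∎

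### 3.7. Proof of Corollary 1.5

The graphs considered have bounded degree, so $W_c>0$ by [19]. By Theorem 1.1, it is enough to prove $W_c<\infty$. We know from [10, 19] that $W_c(\mathbb Z^k)<\infty$ for $k\ge3$. Part (1) therefore follows from Theorem 1.2.

For part (2), we embed $\mathbb Z^{d-1}$ in the infinite cluster. We use two known results.

- *Renormalization* [2, Section 2]. Let $p>p_c$ and $\varepsilon>0$. For $N$ large, tile $\mathbb Z^d$ by boxes of side $N$. One can declare boxes good, and mark a vertex in each good box, with the following properties. The good boxes stochastically dominate site percolation of parameter $1-\varepsilon$. The marked vertices of two good boxes at $\ell^\infty$-distance $1$ in the lattice of boxes are joined by an open path which stays within distance $CN$ of them.
- *Lipschitz percolation* [7, Theorem 1]. For site percolation on $\mathbb Z^d$ with parameter close enough to $1$, there is a.s. a function $F:\mathbb Z^{d-1}\to\mathbb Z$ such that every site $(x,F(x))$ is open and $|F(x)-F(y)|\le1$ whenever $x$ and $y$ are adjacent.

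Choose $\varepsilon$ small enough for the second result to apply to the good boxes. Let $\varphi(x)$ be the marked vertex of the box $(x,F(x))$. This map is injective. The images of adjacent vertices are joined by self-avoiding open paths which stay within distance $CN$ of them. The lengths of these paths, and the number of them through a given edge, are bounded in terms of $N$ and $d$.

All the paths lie in a single infinite open cluster, which is a.s. the only one. So $\mathbb Z^{d-1}$ has an $(\ell,m)$-embedding in that cluster. Since $d-1\ge3$, Theorem 1.2 gives $W_c<\infty$. ∎
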